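# Fixed points of branched coverings of the sphere and Shub's growth rate conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z. Li proved that an expanding Thurston map of degree $d$ has $d+1$ fixed points, counted with local degree. We prove that every orientation-preserving branched covering of the sphere of degree $d\ge2$ has at least $d+1-\tau$, where $\tau$ counts the infinite critical orbits converging to non-attracting fixed points. No expansion, smoothness or postcritical finiteness is assumed, and the bound is sharp. We deduce Shub's growth rate conjecture for all $C^1$ branched coverings of the sphere. Without smoothness, we show that the growth rate inequality can fail only for topological polynomials.

## 1. Introduction

A *branched covering* is a continuous map $f\colon S^2\to S^2$ that has the form $z\mapsto z^m$ near each point $x$, in suitable topological charts. We write $m=\deg_f(x)$ and call $x$ *critical* if $m>1$. Throughout, $d\ge2$ is the number of sheets, and $\varepsilon=+1$ or $-1$ according as $f$ preserves or reverses orientation. By Riemann–Hurwitz, $\sum_x(\deg_f(x)-1)=2d-2$. Hence the set $V$ of critical values satisfies $2\le\#V\le 2d-2$.

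A *Thurston map* is an orientation-preserving branched covering whose critical orbits are finite. A cycle is *exceptional* if it equals its full preimage, that is, if all its points have local degree $d$. At most two points lie on exceptional cycles. A *topological polynomial* is a branched covering with an exceptional fixed point. A *disc* always means a closed Jordan disc.

### Previous results

Li [Li, Theorem 1.1] proved that every *expanding* Thurston map satisfies
$$\sum_{f(p)=p}\deg_f(p)=d+1. \tag{1}$$

Without expansion, even the exponential order of the number of periodic points has been unknown. Shub's conjecture [S1, S2] asserts that every $C^1$ self-map of $S^2$ of degree $\pm d$ satisfies the *growth rate inequality*
$$\limsup_{n\to\infty}\frac1n\log\#\operatorname{Fix}(f^n)\ge\log d. \tag{2}$$
Shub and Sullivan [SS] proved that such a map has infinitely many periodic points. Inequality (2) fails for the non-smooth branched covering $z\mapsto 2z^d/|z|^{d-1}$.

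Besides rational maps and expanding Thurston maps, the main classes for which (2) is known are:

- Thurston maps with non-hyperbolic orbifold that do not have two exceptional fixed points (Iglesias, Portela, Rovella and Xavier [IPRX2]);
- branched coverings having a completely invariant simply connected domain with locally connected boundary, apart from a degenerate case [IPRX1];
- maps with two attracting fixed points, under a homotopical hypothesis (Honorato et al. [H+]);
- $C^1$ maps whose periodic orbits are all isolated as invariant sets (Hernández-Corbato and Ruiz del Portal [HR]);
- $C^1$ maps preserving a singular foliation (Hernández-Corbato, Moreno-Becerra and Sánchez-Gabites [HMS], November 2026, extending Pugh and Shub [PS]).

Xavier's 2026 survey [X] records that the obstructions to (2) are not understood. It singles out Thurston maps with hyperbolic orbifold as a case still to be treated.

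### New results

Call a fixed point $p$ a *sink* if it has arbitrarily small disc neighbourhoods $B$ with $f(B)\subset\operatorname{int}B$. Put
$$w_f(p)=\begin{cases}1&\text{if $p$ is a sink},\\ \deg_f(p)&\text{otherwise.}\end{cases}$$
Two critical values with infinite forward orbits are *equivalent* if their orbits meet. A *tail* is an equivalence class. Let $\tau(f)$ be the number of tails whose orbits converge to a fixed point that is not a sink. Thus $\tau(f)\le\#V$.

**Theorem A.** *Every branched covering $f\colon S^2\to S^2$ with $d\ge2$ sheets satisfies*
$$\sum_{f(p)=p}w_f(p)\ \ge\ \begin{cases}d+1-\tau(f)&\text{if }\varepsilon=+1,\\ d-1&\text{if }\varepsilon=-1.\end{cases}$$
*In particular, every Thurston map, expanding or not, satisfies $\sum_{f(p)=p}\deg_f(p)\ge d+1$.*

Only an inequality is possible in this generality, since a local perturbation can add fixed points. For rational maps, Theorem A reflects Fatou's theorem that every parabolic basin attracts a critical orbit. The theorem shows that the resulting count is purely topological.

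**Theorem B.** *Let $f$ be a branched covering with $d\ge2$ sheets that is not a topological polynomial, or more generally one whose exceptional fixed points are sinks. Then there are $c>0$ and $\lambda<d$ such that*
$$\#\operatorname{Fix}(f^n)\ge d^n-c\lambda^n$$
*for all odd $n$, and for all $n$ if $f$ has no exceptional 2-cycle. In particular, (2) holds.*

**Theorem C.** *Every $C^1$ branched covering with $d\ge2$ sheets satisfies*
$$\#\operatorname{Fix}(f^n)\ge d^n+1-(2d-2)n\qquad\text{for all }n\ge1.$$
*Hence Shub's conjecture holds for all $C^1$ branched coverings of $S^2$. These include all $C^1$ maps of degree $\pm d$ whose Jacobian has finitely many zeros.*

Section 6 shows that Theorem A is sharp in every degree and that Theorem C is sharp for $d=2$. It also shows that the exception in Theorem B is necessary even for Thurston maps with hyperbolic orbifold, and it recovers (1). We do not settle Shub's conjecture for maps that are not branched coverings, such as maps with folds.

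### Method

A single fixed point can have arbitrarily large index, so the Lefschetz formula alone is not enough. We view $f^{-1}$ as a multivalued map of a punctured sphere and show that each of its Nielsen classes has index at most one (Section 2). This requires a substitute for a finite postcritical set. We build one from free discs and Brouwer's translation arcs, using at most $\tau(f)$ translation arcs (Section 3). Each such arc costs one unit in the count (Section 4).

We use the Schoenflies theorem, including the tameness of arcs in $S^2$, without comment.

## 2. An index bound for Nielsen classes

Let $Q\subset S^2$ be a finite set containing $V$. Put $X=S^2\setminus Q$ and $Y=f^{-1}(X)$, so that $f\colon Y\to X$ is a finite covering. Give $X$ the orientation of $S^2$, and give $Y$ the orientation pulled back by $f$.

Let $r\colon Y\to X$ be continuous, with image contained in a compact subset of $X$. Since $f\colon Y\to X$ is proper, the coincidence set
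$$C=\{y\in Y: f(y)=r(y)\}$$
is compact.

Every relatively open and closed set $A\subset C$ has a coincidence index $I(A)\in\mathbb Z$, the local intersection number of $(f,r)$ with the diagonal (see [V, Chapter 7]). This index is additive and homotopy invariant. If $f$ and $r$ map a neighbourhood of $A$ into one oriented chart, then $I(A)$ is the Brouwer degree of $f-r$ near $A$.

Two points of $C$ are in the same *Nielsen class* if they are joined by a path $\gamma$ in $Y$ such that $f\gamma\simeq r\gamma$ in $X$, relative to the endpoints. We say that a class *has a loop* if some loop $\gamma$ in $Y$, based at a point of the class, satisfies $[f\gamma]=[r\gamma]\ne1$ in $\pi_1(X)$.

**Lemma 1.** *There are finitely many Nielsen classes, each open and closed in $C$. Every class $A$ satisfies $I(A)\le1$. If $A$ has a loop, then $I(A)\le0$.*

For single-valued self-maps of graphs and surfaces, such bounds are proved by Jiang [J] and by Jiang, Wang and Zhang [JWZ]. We give a direct proof of the version needed here.

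*Proof.* **Step 1: a covering space.** Let $Z$ be the space of pairs $(y,\sigma)$, where $y\in Y$ and $\sigma$ is a homotopy class of paths in $X$ from $f(y)$ to $r(y)$. The projection $Z\to Y$ is a covering. Over $C$ it has the continuous section $s(y)=(y,\text{constant path})$.

Let $\gamma$ be a path from $y_0\in C$ to $y_1\in C$. Its lift starting at $s(y_0)$ ends at $(y_1,[(f\gamma)^{-1}\cdot r\gamma])$. So the Nielsen classes are the nonempty sets $s^{-1}(Z_0)$, where $Z_0$ is a component of $Z$. This proves the first assertion. Moreover, if the class has a loop, that loop lifts to a non-contractible loop in $Z_0$.

It therefore suffices to prove:

$(*)$ For each component $Z_0$, the set $A=s^{-1}(Z_0)$ has $I(A)\le1$, and $I(A)\le0$ if $Z_0$ is not simply connected.

**Step 2: reduction to a graph.** Statement $(*)$ is unaffected by a homotopy of $r$ with values in a compact subset of $X$. Indeed, such a homotopy defines in the same way a covering of $Y\times[0,1]$, whose components are products $Z_0\times[0,1]$. The coincidences belonging to one component form a compact, relatively open subset of the coincidence set of the homotopy. Hence its slices at times $0$ and $1$ have equal index.

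Choose a finite simplicial graph $\Gamma\subset X$ onto which $X$ deformation retracts. We may then assume that $r(Y)\subset\Gamma$. After a further homotopy with values in $\Gamma$, we may assume that $r(y)\neq f(y)$ at the finitely many points $y$ for which $f(y)$ is a vertex.

The map $\pi\colon Z_0\to X$ given by $\pi(y,\sigma)=f(y)$ is a covering. So $\Lambda=\pi^{-1}(\Gamma)$ is a connected graph and a deformation retract of $Z_0$. The compact set $s(A)$ lies in finitely many open edges of $\Lambda$.

**Step 3: arrows.** At a vertex $(y,\sigma)$ of $\Lambda$, the class $\sigma$ is represented by a unique nonconstant reduced path in $\Gamma$. Its initial direction lifts under $\pi$ to an edge of $\Lambda$ at that vertex. Draw an arrow from the vertex along this edge.

For an edge $E$ of $\Lambda$, let $a(E)\in\{0,1,2\}$ be the number of arrows on $E$. We claim that
$$I(s^{-1}(E))=a(E)-1. \tag{3}$$

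Parametrize $E$ as $(y_x,\sigma_x)$, $x\in[0,1]$. In the universal covering tree $\widetilde\Gamma$, choose an edge over $\pi(E)$ and identify it correspondingly with $[0,1]$. Lift $\sigma_x$ to a path in $\widetilde\Gamma$ starting at $x$, and call its endpoint $g(x)$. Then $g$ is continuous, and $g(x)=x$ exactly when $(y_x,\sigma_x)\in s(A)$.

Define $\kappa\colon\widetilde\Gamma\to\mathbb R$ as follows. It is the identity on $[0,1]$, it equals $-\operatorname{dist}(\cdot,0)$ on the subtree attached at $0$, and it equals $1+\operatorname{dist}(\cdot,1)$ on the subtree attached at $1$. The function $u=\kappa\circ g$ has the same fixed points as $g$, all in $(0,1)$. The arrow at $0$ lies on $E$ exactly when $u(0)>0$. The arrow at $1$ lies on $E$ exactly when $u(1)<1$.

Take oriented coordinates $(x,t)$ along the open edge $\pi(E)$ in which $\Gamma=\{t=0\}$, and lift them by $f$ to $Y$. Near $s^{-1}(E)$ we have
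$$(f-r)(x,t)=(x-\hat u(x,t),\,t),\qquad \hat u(x,0)=u(x).$$
The degree of this map equals that of $x-u(x)$ on $[0,1]$, namely
$$\tfrac12\big(\operatorname{sgn}(1-u(1))+\operatorname{sgn}u(0)\big)=a(E)-1.$$
This proves (3).

**Step 4: counting.** Choose a finite connected subgraph $L\subset\Lambda$ containing $s(A)$. If $Z_0$ is not simply connected, choose $L$ so that it also contains a cycle. Each vertex emits exactly one arrow, so (3) gives
$$I(A)=\sum_{E\subset L}(a(E)-1)\le\#\{\text{vertices of }L\}-\#\{\text{edges of }L\}=\chi(L).$$
We have $\chi(L)\le1$, and $\chi(L)\le0$ if $L$ contains a cycle. ∎

## 3. A substitute for the postcritical set

A *core* is a compact set $K$ with a marked point $e=e_K\in K$, of one of four types.

- **(S)** $K$ is a disc with $f(K)\subset\operatorname{int}K$. The point $e$ is a sink and is the only fixed point in $K$.
- **(N)** $K=\{e\}$, where $e$ is a fixed point that is not a sink.
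- **(F)** $K$ is a point, an arc or a disc, and it is *free*: $f(K)\cap K=\emptyset$.
- **(T)** $K$ is an arc with endpoints $e$ and $f(e)$, the point $e$ is not critical, and $K\cap f^{-1}(K)=\{e\}$.

The next lemma adapts the classical growing-disc construction of Brouwer's translation arcs (see [G]) to branched coverings.

**Lemma 2.** *Let $\Delta$ be a disc containing no fixed point, with $f(\Delta)\cap\Delta\ne\emptyset$. Let $v\in\operatorname{int}\Delta$, and suppose that $\Delta\setminus\{v\}$ contains no critical point. Then $\Delta$ contains either one core of type (T) or two disjoint cores of type (F), whose union contains $v$ and the images of their marked points.*

*Proof.* Identify $(\Delta,v)$ with the closed unit disc and its centre. Let $\Delta'$ be the smallest concentric disc that meets its image. Its radius is positive because $f(v)\ne v$, and its interior $U$ satisfies $f(U)\cap U=\emptyset$.

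Both $U$ and $f(U)$ are open, so
$$f(U)\cap\Delta'=\emptyset,\qquad f(\Delta')\cap U=\emptyset.$$
Thus, whenever $y$ and $f(y)$ both lie in $\Delta'$, they both lie on $\partial\Delta'$.

Choose such a point $y=e$. It is neither fixed nor critical. Let $K$ be the union of the radii from $v$ to $e$ and from $v$ to $f(e)$.

If $f^2(e)\ne e$, then $K\cap f^{-1}(K)=\{e\}$, so $K$ is a core of type (T). If $f^2(e)=e$, take instead the radius from $v$ to $e$, marked at $e$, together with the point $\{f(e)\}$. These are disjoint cores of type (F). ∎

**Proposition 3.** *Suppose that $\operatorname{Fix}(f)$ is finite. There is a finite family $\mathcal K$ of pairwise disjoint cores, at most $\tau(f)$ of them of type (T), whose union contains*
$$\operatorname{Fix}(f)\ \cup\ V\ \cup\ \{f(e_K):K\in\mathcal K\}. \tag{4}$$

*Proof.* Suppose that all accumulation points of an orbit are fixed. Then its distance to the finite set $\operatorname{Fix}(f)$ tends to zero, and so does the distance between consecutive points. Hence the orbit converges.

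So each tail that does not converge to a fixed point has a non-fixed accumulation point. Choose one for each such tail.

Take a disc of type (S) around each sink and a free disc around each distinct chosen point, all pairwise disjoint. Let $D$ be their union. It contains no fixed points other than the sinks.

For each tail $T$, choose a point $v_T$ lying on the orbit of every critical value in $T$. All sufficiently late points of any one of these orbits qualify, so we can also require the following.

- If $T$ converges to a sink, then $v_T\in D$.
- If $T$ does not converge to a fixed point, then $v_T$ lies in the free disc around its chosen accumulation point, and it comes after an earlier visit of one of the orbits to that disc.

Let $P$ be the finite set consisting of the fixed points, the finite orbits of critical values, and, for each $T$, the points strictly preceding $v_T$ on the orbits of the critical values in $T$. The points $v_T$ are distinct and do not belong to $P$. Also
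$$V\cup f(P)\subset P\cup\{v_T\}_T.$$

Each of our free discs meets $P$, and we mark a point of $P$ in it. Regard each point of $P\setminus D$ as a core of type (N) or (F). We now have disjoint cores with union $D\cup P$ and with all marked points in $P$. The only points of (4) that may be uncovered are the points $v_T\notin D$. Their tails converge to fixed points that are not sinks, so there are at most $\tau(f)$ of them.

We cover these points one at a time. Let $v$ be one of them. Let $\Omega$ be the complement of the cores constructed so far, of the other uncovered points $v_T$, and of the critical points other than $v$. It is the complement of finitely many disjoint points, arcs and discs, so it is open and connected. It contains $v$ and no fixed point. Write $S^2\setminus\Omega=D\cup M$, where $M$ is closed and nowhere dense.

The open set $\{y: y\notin D,\ f(y)\notin D\}$ is nonempty, because it contains the limit of the orbit of $v$. Since $f$ is open, $M\cup f^{-1}(M)$ is nowhere dense. So some point $y$ satisfies $y,f(y)\in\Omega$.

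Choose a disc $\Delta\subset\Omega$ containing $v$, $y$ and $f(y)$ in its interior, and add the cores given by Lemma 2. This covers $v$, creates no new uncovered point of (4), and adds at most one core of type (T). ∎

## 4. Proof of Theorem A

We may assume that $k=\#\operatorname{Fix}(f)$ is finite. Take $\mathcal K$ from Proposition 3, and let $t\le\tau(f)$ be the number of its cores of type (T). There are exactly $k$ cores of types (S) and (N). Put
$$Q=V\cup\{f(e_K):K\in\mathcal K\},$$
and define $X$ and $Y$ as in Section 2. The set $Q$ contains every fixed point and lies in the union of the cores.

### The retraction

Choose pairwise disjoint open neighbourhoods $W_K$ of the cores. We will choose discs $B_K\subset W_K$ with $K\subset\operatorname{int}B_K$, and identify each pair $(B_K,e_K)$ with the closed unit disc and its centre.

Define $r$ to be the radial retraction $B_K\setminus\{e_K\}\to\partial B_K$ on each punctured disc, and the identity outside the discs. Since $f(e_K)\in Q$, no marked point lies in $Y$. Therefore $r$ is defined and continuous on $Y$. Its image lies in $S^2\setminus\bigcup_K\operatorname{int}B_K$, a compact subset of $X$. So Lemma 1 applies.

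All fixed points of $f$ lie in the cores. Hence $C$ is the disjoint union of the relatively open and closed sets
$$C_K=C\cap\operatorname{int}B_K.$$
Every $y\in C_K$ satisfies $f(y)\in\partial B_K$.

For each core, $K\cup f(K)\ne S^2$. For type (T), this holds because points near an interior point of the arc are not in $f(K)$. For the other types it is immediate. We take each $B_K$ so close to $K$ that $B_K\cup f(B_K)\ne S^2$.

**Lemma 4.** *The discs and their radial structures can be chosen so that:*

1. *If $K$ has type (S) or (F), then $C_K=\emptyset$.*
2. *Suppose $K=\{e\}$ has type (N), and let $m=\deg_f(e)$. If $\varepsilon m\ne1$, then $C_K$ meets at most $|\varepsilon m-1|$ Nielsen classes. If $\varepsilon m=1$, then every class meeting $C_K$ has a loop.*
3. *If $K$ has type (T), then $C_K$ lies in a single Nielsen class.*

*Proof.* Write $W=W_K$ and $B=B_K$. We are free to shrink $W$.

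(1) If $B$ is close enough to $K$, then $f(B)\subset\operatorname{int}B$ for type (S), and $f(B)\cap B=\emptyset$ for type (F). In both cases $f(B)$ misses $\partial B$.

(2) Take $W$ to be a Jordan domain, and identify $W\setminus\{e\}$ with $\mathbb C^*$. This annulus lies in $X$. Its generating loop is nontrivial in $\pi_1(X)$, because $e\in Q$ and $\#Q\ge2$.

Choose neighbourhoods $O,O'\subset W$ of $e$ such that $f\colon O\to O'$ is the map $z\mapsto z^m$ of the open unit disc in suitable charts. Let $B\subset O\cap O'$ be a small round disc about $e$ in the chart of $O'$. Then $O\cap f^{-1}(\partial B)$ is a Jordan curve in $Y$ that surrounds $e$ and contains $C_K$. Parametrize it positively by a 1-periodic map $\gamma$.

The loop $f\gamma$ winds $\varepsilon m$ times around $e$. The loop $r\gamma$ winds once, because $r$ is homotopic to the identity on $W\setminus\{e\}$. Choose continuous arguments and put
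$$\phi(x)=\frac{\arg f\gamma(x)-\arg r\gamma(x)}{2\pi}.$$
Then $\phi(x+1)=\phi(x)+\varepsilon m-1$, and $\phi(x)\in\mathbb Z$ whenever $\gamma(x)\in C_K$.

Suppose that $\gamma(x_0),\gamma(x_1)\in C_K$ and $\phi(x_0)=\phi(x_1)$. Between these parameters, the paths $f\gamma$ and $r\gamma$ have the same endpoints and the same change of argument. So they are homotopic in $W\setminus\{e\}\subset X$.

It follows that the Nielsen class of $\gamma(x)\in C_K$ is determined by $\phi(x)$ modulo $\varepsilon m-1$. This gives the bound when $\varepsilon m\ne1$. When $\varepsilon m=1$, one full turn of $\gamma$, starting at any point of $C_K$, is a loop for the class of that point.

(3) Since $e$ is not critical, $f$ has an inverse branch $G$ near $f(e)$ with $G(f(e))=e$. Let $K^-$ be the image under $G$ of a short subarc of $K$ ending at $f(e)$. Then $K^-\cap K\subset f^{-1}(K)\cap K=\{e\}$, so $K^-\cup K$ is an arc. Choose a coordinate on the sphere in which
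$$K^-=[-1,0],\qquad K=[0,1],\qquad e=0,\qquad f(e)=1.$$

Make the following choices in order.

- Let $W$ be the open $\eta$-neighbourhood of $[0,1]$, for a small $\eta<1$.
- Let $U=\{|z-1|<\delta\}$, with $\delta<\eta$ so small that $G$ is defined on $U$ and $G(U)\subset W$.
- Let $B$ be the closed $\rho$-neighbourhood of $[0,1]$, with $\rho<\delta$ so small that $B\cap f^{-1}(B)\subset G(U)$.

The last choice is possible by compactness, since $K\cap f^{-1}(K)=\{0\}$ and $G(U)$ is a neighbourhood of $0$. The disc $B$ is convex, and we let $r$ be the projection to $\partial B$ along Euclidean rays from $0$.

The set $J=\partial B\cap U$ is an open arc. Thus $G(J)$ is an open arc in $Y$, and it contains $C_K$.

Since $f([-1,0])\subset K$ and $J\cap K=\emptyset$, the arc $G(J)$ misses $[-1,0]$. As it lies in $W$, it misses all of $(-\infty,0]$. The map $r$ preserves rays from $0$ in $W$. Consequently both $r(G(J))$ and $f(G(J))=J$ lie in
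$$H=W\setminus\big(\operatorname{int}B\cup(-\infty,0]\big)\subset X.$$
Polar coordinates show that $H$ is homeomorphic to $(-\pi,\pi)\times[0,1)$, so $H$ is simply connected. Hence any path $\gamma$ in $G(J)$ between two points of $C_K$ satisfies $f\gamma\simeq r\gamma$. ∎

### The total index

Let $\iota_K=0$ for type (F) and $\iota_K=1$ for the other types. Thus $\iota_K=1$ exactly when $f(e_K)\in\operatorname{int}B_K$. We claim that
$$\varepsilon I(C_K)=\operatorname{ind}(f,B_K)-\iota_K, \tag{5}$$
where $\operatorname{ind}$ is the usual fixed point index.

Work in an oriented planar chart containing $B_K\cup f(B_K)$. Every zero $y$ of $f-r$ in $B_K\setminus\{e_K\}$ satisfies $f(y)\in\partial B_K\subset X$. So the zeros are precisely the points of $C_K$.

On $\partial B_K$ we have $f-r=f-\mathrm{id}$, whose winding number is $\operatorname{ind}(f,B_K)$. On a small concentric circle about $e_K$, the map $f$ is close to $f(e_K)\notin\partial B_K$, while $r$ runs once positively around $\partial B_K$. There the winding number of $f-r$ is $\iota_K$.

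The difference of these winding numbers is the degree of $f-r$ for the orientation of $S^2$. The orientation of $Y$ differs from it by the factor $\varepsilon$. This proves (5).

The Lefschetz–Hopf formula gives $\sum_K\operatorname{ind}(f,B_K)=1+\varepsilon d$. Summing (5), we obtain
$$\varepsilon I(C)=1+\varepsilon d-k-t. \tag{6}$$

### Conclusion

Let $\mathcal N$ be the set of fixed points that are not sinks.

Suppose that $\varepsilon=+1$. By (5), $I(C_K)=-1$ for every core of type (T). Consider a Nielsen class that meets no $C_K$ of type (N). By Lemma 4, it is a union of entire sets $C_K$ of type (T), so its index is negative. A class meeting $C_{\{p\}}$, where $p\in\mathcal N$ is not critical, has a loop. Its index is at most $0$ by Lemma 1.

By Lemma 4, at most $\sum_{p\in\mathcal N}(\deg_f(p)-1)$ classes remain. Each has index at most $1$ by Lemma 1. Thus (6) gives
$$d+1-k-t=I(C)\le\sum_{p\in\mathcal N}(\deg_f(p)-1)=\sum_{f(p)=p}w_f(p)-k.$$
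Since $t\le\tau(f)$, this is the required inequality.

Suppose that $\varepsilon=-1$. By Lemma 4, there are at most $t+\sum_{p\in\mathcal N}(\deg_f(p)+1)$ classes. Lemma 1 and (6) give
$$d-1+k+t=I(C)\le t+\sum_{p\in\mathcal N}(\deg_f(p)+1)\le t+k+\sum_{f(p)=p}w_f(p).$$
This proves Theorem A. ∎

## 5. Periodic points

The critical values of $f^n$ lie in $V\cup f(V)\cup\dots\cup f^{n-1}(V)$. Therefore $\tau(f^n)\le(2d-2)n$. Since $(2d-2)n\ge2$, Theorem A gives, for either orientation,
$$\sum_{f^n(p)=p}w_{f^n}(p)\ge d^n+1-(2d-2)n. \tag{7}$$

**Proof of Theorem B.** If $w_{f^n}(p)>1$, then $p$ lies on a cycle of $f$ containing a critical point. These cycles form a finite set independent of $n$.

If such a cycle has length $\ell$ and is not exceptional, then $M=\deg_{f^\ell}(p)<d^\ell$ and $w_{f^n}(p)\le M^{n/\ell}$. An exceptional fixed point is by hypothesis a sink of $f$, hence of $f^n$, and has weight $1$. An exceptional 2-cycle contains no fixed point of $f^n$ when $n$ is odd.

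Choose $\lambda\in(1,d)$ larger than all the numbers $M^{1/\ell}$. For the stated values of $n$, the left side of (7) is at most $\#\operatorname{Fix}(f^n)+O(\lambda^n)$. The theorem follows. ∎

**Proof of Theorem C.** We use the known observation that a critical fixed point $p$ of a $C^1$ branched covering $F$ is a sink (compare [X, §2]).

To see this, suppose that $DF(p)\neq0$. In suitable $C^1$ charts at source and target, $F(x,y)=(x,g(x,y))$. Its local Brouwer degree is then, up to sign, that of $y\mapsto g(0,y)$, which lies in $\{-1,0,1\}$. This contradicts $\deg_F(p)\ge2$. So $DF(p)=0$, and $p$ is a sink.

Applied to $F=f^n$, this shows that every weight in (7) equals $1$, which proves the inequality.

For the last assertion, let $f$ be $C^1$ with finite singular set $\Sigma$. Each fibre is discrete away from $\Sigma$, so $\Sigma'=f^{-1}(f(\Sigma))$ is compact and countable. The map $S^2\setminus\Sigma'\to S^2\setminus f(\Sigma)$ is a proper local homeomorphism, hence a finite covering. So $S^2\setminus\Sigma'$ has finitely generated homology, and $\Sigma'$ is finite by Alexander duality. The classification of finite coverings of a punctured disc now shows that $f$ is a branched covering. ∎

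## 6. Sharpness

### The term $\tau(f)$

The rational map $f(z)=z+z^{1-d}$ has degree $d$. Its only fixed point is $\infty$, which is not critical. Its critical points are the $d$ roots of $z^d=d-1$ and, if $d\ge3$, the point $0$, which maps to $\infty$. Thus $\tau(f)\le d$. Theorem A forces $\tau(f)=d$, and equality holds.

### The linear term in Theorem C

For $n\ge3$, put $\omega=e^{2\pi i/n}$ and
$$f(z)=\frac{z(z+\omega)}{1+\omega z}.$$
This quadratic map fixes $0$ and $\infty$, both with multiplier $\omega$. Each has multiplicity at least $n+1$ as a fixed point of $f^n$ [M, §10]. The total multiplicity is $2^n+1$, so $\#\operatorname{Fix}(f^n)\le2^n+1-2n$. Hence the bound in Theorem C is attained for $d=2$ and each $n\ge3$.

### The exception in Theorem B

For each $d\ge2$ there is a Thurston map of degree $d$ with hyperbolic orbifold and only finitely many periodic points.

Let $R(z)=1-z^d$, which maps $[0,1]$ to itself. Write $z\notin[0,1]$ as $x+s\nu$, where $x$ is the nearest point of $[0,1]$, $s>0$ and $|\nu|=1$. Define
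$$h(z)=x+\tfrac12\big((1+s)^{1/d}-1\big)\nu,$$
and let $h$ fix $[0,1]\cup\{\infty\}$ pointwise. Then $h$ is an orientation-preserving homeomorphism.

The map $f=h\circ R$ has critical cycles $\{\infty\}$ and $\{0,1\}$, and its only critical points are $0$ and $\infty$. So it is a Thurston map with hyperbolic orbifold of signature $(\infty,\infty,\infty)$.

Since $|R(z)-R(x)|\le(1+s)^d-1$, we have
$$\operatorname{dist}(f(z),[0,1])\le\tfrac12\operatorname{dist}(z,[0,1]).$$
Thus every periodic point other than $\infty$ lies in $[0,1]$. There $f=R$ is decreasing, so these points are among the finitely many roots of $R(R(x))=x$.

### Equality for expanding maps

Call a fixed point $p$ a *source* if it has a connected open neighbourhood $U$ such that the component $U_n$ of $f^{-n}(U)$ containing $p$ has diameter tending to zero. Every fixed point of an expanding Thurston map is a source: take $U$ to be a 0-flower, so that $U_n$ is an $n$-flower [BM, Chapter 5].

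The following complement to Theorem A therefore contains (1). It is a local index computation, closely related to the results on sources in [HR]. The use of primes follows [Li].

**Proposition 5.** *If $f$ preserves orientation and all its fixed points are sources, then $\sum_{f(p)=p}\deg_f(p)=d+1$.*

*Proof.* Let $f\colon O\to O'$ be a normal form $z\mapsto z^m$ at a fixed point $p$. Shrink $U$ to a Jordan domain so that $\overline{U_n}\subset O\cap O'$ for all $n\ge0$. Inductively, $U_{n+1}=O\cap f^{-1}(U_n)$ is a Jordan domain, and $f^n\colon\partial U_n\to\partial U$ has degree $m^n$.

Take $n$ so large that $\overline{U_n}\subset U$. A fixed point of $f^n$ in $\overline{U_n}$ has its whole orbit in $O$. It therefore lies in $U_{jn}$ for every $j$, and equals $p$. Contracting $\partial U_n$ to $p$ inside $U$ shows that $f^n(z)-z$ and $f^n(z)-p$ have the same winding number on $\partial U_n$. Hence $\operatorname{ind}(f^n,p)=m^n$.

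If $n$ is prime and $p$ is a fixed point of $f$ isolated in $\operatorname{Fix}(f^n)$, then $\operatorname{ind}(f^n,p)\equiv\operatorname{ind}(f,p)\pmod n$ [D]. So $\operatorname{ind}(f,p)\equiv m\pmod n$ for all large primes $n$, and $\operatorname{ind}(f,p)=m$. The Lefschetz–Hopf formula completes the proof. ∎
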